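\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mlem}[thm]{Main Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\hW}{\widehat W}
\newcommand{\hd}{\hat d}

\begin{document}
\title{C(6) groups are hyperbolic apart from their $F\times\Z$ subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a finitely presented C(6) group acts acylindrically on a hyperbolic graph obtained by coning off finitely many centralizers, each virtually the product of a free group $F$ with $\Z$. Every subgroup is therefore finite, virtually $F\times\Z$, or acylindrically hyperbolic.
\end{abstract}
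\maketitle

\section{Introduction}

This paper determines how far a C(6) group can be from being hyperbolic. We write $C(z)$ for the centralizer of $z$.

\begin{main}
Let $G$ have a finite C(6) presentation with generating set $S$. There are infinite order elements $z_1,\dots,z_n$, where $n\ge0$ and each $C(z_i)$ is virtually $F_k\times\Z$ for some $k\geq1$, such that the Cayley graph $\widehat G$ of $G$ with respect to $S\cup C(z_1)\cup\dots\cup C(z_n)$ has the following properties.
\begin{enumerate}
\item $\widehat G$ is hyperbolic, and $G$ acts acylindrically on it.
\item A subgroup has bounded orbits in $\widehat G$ if and only if it is finite or has a finite index subgroup conjugate into some $C(z_i)$.
\item This is the largest acylindrical action: for every acylindrical action of $G$ on a hyperbolic space $Y$, the orbit map $\widehat G\to Y$ is Lipschitz.
\end{enumerate}
\end{main}

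\begin{cor}\label{cor:sub}
Every subgroup of a finitely presented C(6) group is finite, or is virtually $F\times\Z$ with $F$ free and possibly trivial, or is acylindrically hyperbolic. An infinite order element is loxodromic on $\widehat G$ if and only if none of its nontrivial powers lies in a subgroup $\Z^2$.
\end{cor}

An action is \emph{acylindrical} if for each $\epsilon$ there are $R,N$ such that, for any two points at distance at least $R$, at most $N$ elements move both by at most $\epsilon$. A group is \emph{acylindrically hyperbolic} if it is not virtually cyclic and has such an action, with unbounded orbits, on a hyperbolic space \cite{Osin}.

A finite C(7) presentation defines a hyperbolic group. A C(6) complex can contain flat planes, and Ivanov and Schupp showed that these are the only obstruction to hyperbolicity \cite{IS}. Bigdely and Wise raised the problem of how badly hyperbolicity can fail, and proved that a C(6) group contains no $F_2\times F_2$, although it can contain $F_2\times\Z$ \cite{BW}. The Main Theorem says that finitely many subgroups $F\times\Z$ account for the entire failure. For finite presentations their theorem is a special case of Corollary~\ref{cor:sub}, and we do not use it. The corollary also excludes infinite simple subgroups, and by \cite{DGO} it makes every subgroup virtually abelian or SQ-universal. It fails for both of the other Euclidean conditions: $F_2\times F_2$ is C(4)-T(4), and groups acting freely and cocompactly on thick $\widetilde A_2$ buildings are C(3)-T(6).

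The closest earlier results concern isolated flats. Wise observed that CAT(0) complexes of regular hexagons have isolated flats (see \cite{Hruska}), and Munro and Wise proved that groups satisfying a strict form of C(6) are hyperbolic relative to virtually abelian subgroups \cite{MunroWise}. These hypotheses exclude $F_2\times\Z$. Gruber and Sisto established acylindrical hyperbolicity under the graphical C(7) condition \cite{GS}. For general C(6) groups, centralizers were described by Osajda and Prytu\l a \cite{OPry}, and recent work gives a flat torus theorem \cite{Duda} and exactness \cite{BCGO}. Our graph is modelled on the star metric of Kim and Koberda for right-angled Artin groups \cite{KK}, and on the largest acylindrical action of a hierarchically hyperbolic group \cite{ABD}. Those theories do not apply here, since Munro and Petyt found a C(6) group with no coarse median structure \cite{MP}.

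The geometric reason for the Main Theorem is that flats cannot branch in an uncontrolled way. For entire planes this reads as follows.

\begin{thm}\label{thm:planes}
Every flat plane in the universal cover of a finite C(6) complex is invariant under a group element that translates it along one of its three families of bands. The translation length is bounded in terms of the complex.
\end{thm}

Section~\ref{sec:sc} lists the known results that we use. Section~\ref{sec:honey} treats honeycombs and their bands. Section~\ref{sec:branch} studies branching and contains the key step, Main Lemma~\ref{corner}. Section~\ref{sec:cone} proves hyperbolicity, and Section~\ref{sec:acyl} proves acylindricity. Section~\ref{sec:main} identifies the subgroups with bounded orbits and completes the proof.

\section{Small-cancellation theory}\label{sec:sc}

A 2-complex is C(6) if no attaching map is a concatenation of fewer than six pieces; see \cite{McW}.

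\begin{conv}
The group $G$ is the fundamental group of a finite C(6) complex, and $X$ is the universal cover, in which 2-cells with the same boundary cycle are identified. After attaching a bigon with a free edge to each isolated 1-cell, we assume that every 1-cell lies on a 2-cell. A \emph{cell} is a closed 2-cell of $X$, and $\kappa$ is the largest perimeter of a cell. Note that $G$ acts freely on $X^0$. A quantity is \emph{bounded} if it has a bound depending only on $X$ and on the constants in the statement being proved.
\end{conv}

\begin{lem}[\cite{Wise,OPry}]\label{helly}
Cells embed in $X$. Two distinct cells that meet do so in an arc or a vertex. Pairwise intersecting cells have nonempty connected intersection. The boundary of a cell is not covered by five other cells.
\end{lem}

The \emph{Wise graph} $W$ has a vertex for each cell and an edge for each pair of intersecting cells. It has bounded valence, and $G$ acts properly and cocompactly on it. Let $d$ be its metric, and let the \emph{interval} $I(x,y)$ be the set of vertices on geodesics from $x$ to $y$. A set $Y$ is \emph{convex} if it contains the interval between any two of its points. We write $N_k(Y)$ for its $k$-neighborhood.

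Wise proved that $W$ is the 1-skeleton of a systolic complex \cite{Wise,OPry}. This has the following standard consequences \cite{Chepoi,JS,CCHO}.
\begin{itemize}
\item[(W1)] There are no induced cycles of length 4 or 5. Every embedded cycle bounds a triangulated disc diagram. In one of minimal area, interior vertices have valence at least 6, and the link of an interior vertex of valence 6 maps to an induced hexagon.
\item[(W2)] If $Y$ is convex then so is $N_k(Y)$. The neighbors of a vertex that are closer to $Y$ are pairwise adjacent. Two adjacent vertices at the same positive distance from $Y$ have a common neighbor closer to $Y$.
\item[(W3)] Any vertices $x_1,x_2,x_3$ have a \emph{quasi-median} $x_1',x_2',x_3'$. For $i\ne j$, some geodesic passes through $x_i,x_i',x_j',x_j$ in this order. Moreover there is $n$ such that each $x_i'$ is at distance $n$ from every point of the interval between the other two.
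\end{itemize}

We also use four facts about $G$.
\begin{itemize}
\item[(G1)] The centralizer of an infinite order element is virtually $F_k\times\Z$ with $k\ge0$ \cite[Thm~B]{OPry}.
\item[(G2)] Finite subgroups fix points of $X$, and so have bounded order \cite[Thm~G]{OPry}.
\item[(G3)] Every subgroup $\Z^2$ preserves an isometrically embedded copy of the triangular lattice in $W$ \cite[Thm~6.1]{Elsner}.
\item[(G4)] There is a metrizable $G$-equivariant compactification $W\cup\partial W$ in which sequences at bounded distance have the same limit points in $\partial W$. Any two vertices are joined by a so-called good geodesic, and points of $\partial W$ are classes of good geodesic rays at bounded distance from each other. If $v_j\to\xi\in\partial W$, then good geodesics from a fixed vertex to $v_j$ subconverge to a ray representing $\xi$ \cite{OPrz}.
\end{itemize}

\section{Honeycombs}\label{sec:honey}

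\begin{defn}[Ring]
A \emph{ring} of a cell $R$ is a set of six other cells covering $\partial R$. Their intersections with $R$ are the \emph{sides} of $R$ for this ring.
\end{defn}

No side can be omitted from the cover. So the sides are nontrivial arcs, they are cyclically ordered, and only consecutive ones meet. By Lemma~\ref{helly} a ring is thus an induced hexagon of neighbors of $R$. Conversely, such a hexagon is a ring, since a hexagon is not the intersection graph of a family of intervals of a line. We use the C(6) condition mostly in the following form:
\begin{equation}\tag{$*$}
\parbox{0.85\textwidth}{No other cell contains two consecutive sides of $R$, and no two other cells cover three consecutive sides of $R$.}
\end{equation}

Let $\Lambda$ be the triangular lattice, with unit vectors $e_j$ at angles $j\pi/3$, and with hexagonal balls $B(x,r)$. Lines and segments in $\Lambda$ are always parallel to some $e_j$. A \emph{polygon} is an intersection of half-planes bounded by such lines.

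\begin{defn}[Honeycomb]
A \emph{honeycomb} is a map $f$ from a polygon $D$ to $W$ such that, for each $x\in D$, the restriction of $f$ to the neighbors of $x$ in $D$ extends to an isomorphism from the hexagon around $x$ to a ring of $f(x)$. It is a \emph{band} if $D$ lies in a line, a \emph{strip} if $D$ is a union of parallel lines, and a \emph{plane} if $D=\Lambda$. A \emph{flat polygon} is a simplicial map $D\to W$ satisfying the ring condition at the interior vertices.
\end{defn}

\begin{lem}\label{unique}
Let $f$ be a honeycomb.
\begin{enumerate}
\item The three cells on a unit triangle meet in a single vertex.
\item Suppose $f$ sends $x$ to $S$ and three consecutive neighbors of $x$ to $R_1,R_2,R_3$. Then $S$ is the only cell with a ring in which $R_1,R_2,R_3$ are consecutive.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Suppose the intersection is a nontrivial arc. At most one of the three pairwise intersections continues past each end of the arc. So one of them lies in the third cell (cf.\ \cite{Duda}), and a side could be omitted from a ring.

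(2) Let $S'$ be another such cell, and let $J=S\cap R_2$. The arc $S'\cap R_2$ meets $R_1$ and $R_3$. It contains $J$, for otherwise $R_1,S,R_3,S'$ cover $\partial R_2$. It does not contain $R_1\cap R_2$, by $(*)$. Nor does it contain a nontrivial proper part of $R_1\cap R_2$, since that part would be the entire side $S'\cap R_1$ and could be omitted. The same holds for $R_3$, so $S'\cap R_2=J$. Now $S\cap R_1$ and $S'\cap R_1$ leave an endpoint of $J$ in the same direction, so they are nested. Hence one of $S,S'$ contains two consecutive sides of the other.
\end{proof}

By (1), an element of $G$ is determined by its effect on a unit triangle of a honeycomb. Suppose two honeycombs agree on a unit triangle, and take all unit triangles that can be reached from it through edge-adjacent triangles on which they agree. By (2) their union has no reflex corner, so it is a polygon. We call it the \emph{agreement polygon}.

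Let $(a_i)$ be a band. Its \emph{rungs} are the arcs $a_i\cap a_{i+1}$. The two arcs of $\partial a_i$ between its two rungs are its \emph{flanks}. The flanks concatenate to form two paths, called \emph{slopes} as in \cite{BW}. Each flank is covered by two cells of a ring, and any two other cells covering it can take their place. In particular this applies to $b,b'$ whenever $a_{i-1},b,b',a_{i+1}$ is a path of neighbors of $a_i$. We shall use two consequences without comment. Honeycombs lying along different slopes of a band can be glued along it, after deleting end cells. If a side of a flat polygon maps to a band, then the inner vertices of that side can be added to the honeycomb formed by the interior vertices.

\begin{lem}\label{band}
In a band, $a_i$ is the only common neighbor of $a_{i-1}$ and $a_{i+1}$. For convex $Y$, the function $i\mapsto d(a_i,Y)$ is convex. Bands are geodesics and are convex.
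\end{lem}
\begin{proof}
A second common neighbor meets $a_i$ by (W1). It then meets both rungs of $a_i$, so it contains a flank, and $\partial a_i$ is covered by five cells.

Suppose $d(a_{i-1},Y)<d(a_i,Y)\ge d(a_{i+1},Y)$. By (W2), $a_{i-1}$ and $a_{i+1}$ are adjacent or have a common neighbor closer to $Y$ than $a_i$. Both are impossible. Together with the symmetric statement, this proves convexity of the function. Taking $Y=\{a_0\}$ shows that the band is a geodesic.

Let $c\ne a_{i-1}$ be a neighbor of $a_i$ that is closer to $a_0$. By (W2), $c$ and $a_{i-1}$ have a common neighbor closer to $a_0$, which by induction is $a_{i-2}$. This contradicts the first assertion.
\end{proof}

The next two lemmas are versions of familiar facts about systolic complexes; compare \cite{Elsner,OPrz}.

\begin{lem}\label{trap}
Let $(a_i)$ be a geodesic of length $n\le\infty$ at constant distance $w$ from a convex set $Y$. Suppose no vertex closer to $Y$ is adjacent to both $a_{i-1}$ and $a_{i+1}$. Then $(a_i)$ is the base of a flat trapezoid with acute base angles and height $\min(w,n)$, whose $j$th line is at distance $w-j$ from $Y$.
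\end{lem}
\begin{proof}
Let $b_i$ be a common neighbor of $a_i,a_{i+1}$ closer to $Y$. By hypothesis $b_{i-1}$ is not adjacent to $a_{i+1}$, and $b_{i+1}$ is not adjacent to $a_i$. So $b_{i-1}$ and $b_i$ are distinct, and they are adjacent by (W2). Apply (W1) to the path $b_{i-1},a_i,a_{i+1},b_{i+1}$. Its ends are distinct, are not adjacent, and have no common neighbor closer to $Y$. We can therefore repeat the construction to get a further line $(c_i)$, and the hexagon $b_{i-1},a_i,a_{i+1},b_{i+1},c_i,c_{i-1}$ around $b_i$ is induced.
\end{proof}

The hypothesis on $a_{i\pm1}$ holds for bands. If $Y$ is also a band and $w<n$, then the top of the trapezoid is a subband of $Y$, and the trapezoid without its slanted sides is a honeycomb. For a bi-infinite base we get a strip.

\begin{lem}\label{para}
Suppose $p,q\in I(x,y)$ do not lie on a common geodesic from $x$ to $y$. Then they are the obtuse corners of a flat parallelogram with acute corners $s\in I(x,p)\cap I(x,q)$ and $t\in I(p,y)\cap I(q,y)$. Its geodesics from $s$ to $t$ map to parts of geodesics from $x$ to $y$.
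\end{lem}
\begin{proof}
Geodesics through $p$ and $q$ contain an embedded bigon with $p$ and $q$ on different sides. Fill it by a minimal diagram. A vertex lying on $j$ triangles has curvature $3-j$ if it is on the boundary and $6-j$ otherwise. The total curvature is 6.

Each end of the bigon contributes at most 2. Along a geodesic side each curvature is at most 1, and any two positive values are separated by a negative one, since otherwise there is a shortcut. So each side contributes at most 1. Equality must hold throughout. Thus the interior is flat, and the nonzero curvatures along each side are $1,-1,\dots,1$. The diagram is therefore the region of $\Lambda$ between two staircases with steps $e_0,e_1$. No staircase in this region contains both $p$ and $q$, so the region contains the required parallelogram.
\end{proof}

\begin{cor}\label{isom}
\begin{enumerate}
\item A honeycomb $f$ is an isometric embedding, and $I(f(s),f(t))$ lies within distance 1 of its image.
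\item $I(x,y)\subseteq N_{d(x,x')}(I(x',y))$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) By Lemma~\ref{band} we may assume that $s,t$ are the acute corners of a parallelogram. Let $q$ be the cell at an obtuse corner, and let $a,b$ precede and follow it on the two sides leading from $f(s)$ to $f(t)$. The only neighbor of $q$ closer to $f(s)$ is $a$, and $b$ is neither equal nor adjacent to $a$. By (W2), the distance from $f(s)$ increases from $q$ to $b$. It continues to increase by Lemma~\ref{band}, so the two sides form a geodesic.

Any other $p\in I(f(s),f(t))$ is opposite $q$ in a flat parallelogram, whose sides at $q$ run along these two convex bands. By Lemma~\ref{unique}(2) and induction, its interior agrees with $f$.

(2) Let $x,x'$ be adjacent. By (W2) there is $c\in I(x,y)\cap I(x',y)$ with $d(x,c)\le1$. Let $p\in I(x,y)$ with $p\neq x$ and $p\notin I(c,y)$. Lemma~\ref{para} for $p,c$ gives $t\in I(c,y)$ with $d(p,t)=d(s,c)\le1$.
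\end{proof}

A band \emph{runs toward} $y$ if each of its steps decreases the distance to $y$.

\begin{lem}\label{fewbands}
Take all bands that start at $v$ and run toward $y$, and delete the last three cells of each. The results are initial segments of a bounded number of bands.
\end{lem}
\begin{proof}
The shortened bands form a rooted tree of bounded valence. It suffices to bound the number of branch points along one band $(a_0,\dots,a_n)$.

Suppose $(a_i')$ separates from it after $a_j$. Apply Lemma~\ref{para} to $a_n,a'_{j+3}\in I(a_j,y)$. Since bands are convex, the parallelogram has an acute corner at $a_j$ and sides along the two bands. Let $b^j_j=a'_{j+1},b^j_{j+1},\dots$ be its line next to $(a_i)$, indexed so that $b^j_i$ is adjacent to $a_i$ and $a_{i+1}$.

Let $j<k$ be branch points, and suppose $b^j_{n-1}=b^k_{n-1}$. By Lemma~\ref{unique}(2) and descending induction, $b^j_k=b^k_k$. Then $b^j_{k-1}$ is a common neighbor of $a_{k-1}$ and $b^k_k$. This contradicts Lemma~\ref{band} for the band separating after $a_k$. So different branch points give different neighbors of $a_{n-1}$.
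\end{proof}

\section{Branching}\label{sec:branch}

A band $b=(b_0,\dots,b_{n-1})$ is \emph{adjacent} to a band $a=(a_0,\dots,a_n)$ if together they form a honeycomb in which $b_i$ meets $a_i$ and $a_{i+1}$. Then $b$ lies along one slope of $a$. Let $s_i(b)$ and $t_i(b)$ be the lengths of $b_i\cap a_i$ and $b_i\cap a_{i+1}$. We say that $a$ \emph{branches} if two different bands are adjacent to it along the same slope.

\begin{lem}\label{inter}
Let $b,c$ be adjacent to $a$ along the same slope. Either $b=c$, or the numbers $t_i(b)-t_i(c)$ and $s_i(c)-s_i(b)$ are all nonzero and have the same sign.
\end{lem}
\begin{proof}
If $s_i(b)\le s_i(c)$ and $t_i(b)\le t_i(c)$, or the reverse, then $b_i=c_i$ by $(*)$. Moreover $t_{i-1}(b)+s_i(b)=t_{i-1}(c)+s_i(c)$, since both are the length of a flank of $a_i$.
\end{proof}

\begin{defn}[Periodic]
Let $z\in G$ and let $e$ be one of the $e_j$. A honeycomb $f$ is \emph{$z$-periodic} in direction $e$ with period $m$ if $zf(u)=f(u+me)$ whenever both are defined. For a band we also require that $z$ preserve each slope.
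\end{defn}

If its lines in direction $e$ all have length at least $m+3$, then $f$ extends to a $z$-periodic strip.

\begin{lem}\label{spread}
If $a$ is $z$-periodic with period $m$, then so is every adjacent band $b$ of length greater than $(\kappa+1)m$.
\end{lem}
\begin{proof}
Compare $(b_i)$ with $(z^{-1}b_{i+m})$. If they differ, then by Lemma~\ref{inter} the integers $t_0(b),t_m(b),\dots,t_{\kappa m}(b)\in[1,\kappa]$ are strictly monotone. This is impossible.
\end{proof}

Periodicity thus spreads from a segment, one line at a time, through the two equilateral triangles erected on it, apart from their tips.

\begin{lem}\label{branch}
There is $m_0$ such that every branching band of length greater than $m_0$ is periodic with period $m_0$.
\end{lem}
\begin{proof}
Let $b,c$ be adjacent to $a$ along the slope $\ell$, with $t_i(b)<t_i(c)$. Prolong $\ell$ along the two end cells of $a$. Write $a_0,b_0,c_0,a_1,b_1,\dots$ as $x_0,x_1,x_2,\dots$. By Lemma~\ref{inter} there are points $p_1<p_2<\cdots$ of $\ell$ such that $x_k$ joins $\ell$ at $p_k$ and leaves it at $p_{k+3}$.

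No cell other than $x_k$ contains both the rung $x_{k-3}\cap x_k$ and the arc $[p_k,p_{k+1}]$. For $x_k=a_i$ or $c_i$ these are two consecutive sides. For $x_k=b_i$, such a cell and $c_i$ would cover three consecutive sides.

The triple $(x_{k-3},x_{k-2},x_{k-1})$ determines $[p_k,p_{k+1}]$, which is the closure of $(x_{k-2}\cap x_{k-1})\setminus x_{k-3}$. It also determines the direction in which the rung leaves $p_k$ along $\partial x_{k-3}$. Two candidates for $x_k$ therefore have nested rungs, and so they coincide. Thus three consecutive terms determine the next term, and by symmetry the preceding one.

Let $N$ be the number of $G$-orbits of ordered triples of pairwise intersecting cells. Some $g\in G$ takes $(a_i,b_i,c_i)$ to $(a_{i+j},b_{i+j},c_{i+j})$ with $0<j\le N$. Then $gx_k=x_{k+3j}$ for all $k$, and we take $m_0=N!$.
\end{proof}

From now on, periods are equal to a multiple $m$ of $m_0$ unless stated otherwise, and $L=L(m)=10(\kappa+1)m$. We choose $m$ in Lemma~\ref{exist}. A \emph{torus plane} is a plane that is periodic in all directions $e_j$. Two torus planes that agree on a ball of radius $2m$ are equal.

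\begin{lem}\label{torus}
Let $P$ be a periodic strip, and let $\sigma$ be a transverse segment of length at least $L$ that maps to a periodic band. Then $P$ agrees with a torus plane on the lines that meet $\sigma$.
\end{lem}
\begin{proof}
Discard the other lines. Let $P$ be $z$-periodic in direction $e$, and let $\sigma$ be $z'$-periodic in direction $e'$. By Lemma~\ref{spread}, $P$ is $z'$-periodic on the first $3m$ lines of a triangle erected on $\sigma$. This region contains a unit triangle and its translates by $me$, $me'$ and $me+me'$, so $z$ and $z'$ commute. Hence $z'P$ and $P(\cdot+me')$ are both $z$-periodic, and their agreement polygon is a union of lines. It meets every line on which both are defined. So $P$ is $z'$-periodic, and it extends to a torus plane.
\end{proof}

We now show that a periodic region of a honeycomb cannot end in an obtuse corner.

\begin{mlem}\label{corner}
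Let $f$ be a honeycomb and let $P$ be a strip that is periodic in direction $e_0$, both defined on $B(0,L)$. If they agree on the rhombus $\{ie_2+je_4:0\le i,j\le L\}$, then they agree at $e_1$ or at $e_5$.
\end{mlem}
\begin{proof}
Suppose not. Then the bands $(P(ie_2))$ and $(P(ie_4))$, $0\le i\le L$, both branch, so they are periodic. By Lemma~\ref{torus}, $P$ agrees with a torus plane $T^+$ on the horizontal lines $0,\dots,L$, and with a torus plane $T^-$ on the lines $-L,\dots,0$. Put
\[R=f(0),\quad S=f(e_0),\quad S'=P(e_0)=T^\pm(e_0),\quad R^+=T^+(e_5),\quad R^-=T^-(e_1).\]
By Lemma~\ref{spread}, the band $(f(e_1+ie_2))_{0\le i<L}$ extends to a bi-infinite periodic band adjacent to $(T^+(ie_2))_{i\in\Z}$. Let $U$ be its cell with index $-1$. Then $f(e_1),R,R^+$ are consecutive in a ring of $U$. Symmetrically, we obtain a cell $V$ with a ring in which $f(e_5),R,R^-$ are consecutive.

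Orient the arc of $\partial R$ that leads from $f(e_2)$ to $f(e_4)$ and avoids $f(e_3)$. On it, write $S\cap R=[p,q]$ and $S'\cap R=[p',q']$. By construction,
\[U\cap R=[p,q'],\qquad V\cap R=[p',q].\]
In particular $p$ and $p'$ both precede $q$ and $q'$. Lemma~\ref{inter} gives $p\ne p'$ and $q\ne q'$, so $S,S',U,V$ are distinct. It also shows that $U\cap R^+\subset S'$ if $p<p'$, and that $S'\cap R^+\subset U$ if $p'<p$. Symmetric statements hold for $V$.

The arcs $U\cap f(e_1)$ and $S\cap f(e_1)$ leave $p$ in the same direction, so they are nested. Suppose $U\cap f(e_1)\subset S$. If $q'<q$, then $S$ contains two consecutive sides of $U$. If $p<p'$, then $S$ and $S'$ cover three consecutive sides of $U$. Hence $p'<p<q<q'$. But now $U\cup V$ contains $S'\cap R^+$, $S'\cap R$ and $S'\cap R^-$. So $\partial S'$ is covered by the five cells
\[U,\quad T^+(e_0+e_5),\quad P(2e_0),\quad T^-(e_0+e_1),\quad V,\]
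which is impossible.

Therefore $S\cap f(e_1)\subset U$, and by symmetry $S\cap f(e_5)\subset V$. Since $[p,q]\subset[p,q']\cup[p',q]$, the cells $U$ and $V$ cover three consecutive sides of $S$. This contradicts $(*)$.
\end{proof}

\begin{defn}[Fault]
A \emph{fault} of a honeycomb $f$ is a segment $\lambda$ of length at least $10L$ with the following property. There is a torus plane $T$ such that $f=T$ on the triangle erected on one side of $\lambda$, while $f$ and $T$ have different adjacent bands on the other side. The \emph{element} of the fault is the $y\in G$, defined up to inversion, for which $T$ is $y$-periodic in the direction of $\lambda$.
\end{defn}

\begin{lem}[Faults do not end]\label{fault}
Let $\lambda'$ be a segment containing the fault $\lambda$. If $f$ is defined on the $10L$-neighborhood of $\lambda'$, then $f=T$ on $\lambda'$.
\end{lem}
\begin{proof}
Otherwise we can choose coordinates so that $f=T$ on a horizontal segment $\mu\supseteq\lambda$ with right endpoint $0\in\lambda'$, while $f(e_0)\ne T(e_0)$. Let the triangle lie below $\lambda$. By Lemma~\ref{spread}, $f$ is $y$-periodic on the lines $-4L,\dots,4L$ of the rhombus with diagonal $\mu$. Extend these to a periodic strip $P$. Then $P=T$ on the lines $j\le0$, and $P\neq T$ on line 1.

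The agreement polygon of $f$ and $P$ contains this truncated rhombus and omits $e_0$. So its right-hand boundary passes through $0$. By Main Lemma~\ref{corner}, this boundary has no corner between the lines $-L$ and $L$. It is therefore a segment there, and its band branches. By Lemmas~\ref{branch} and~\ref{torus}, $P$ agrees with a torus plane on the lines $-L,\dots,L$. That plane agrees with $T$ on the lower lines, so it is $T$. This is a contradiction on line 1.
\end{proof}

By Lemma~\ref{spread}, $f$ is then $y$-periodic on the rhombus with diagonal $\lambda'$, as far as its lines are long and lie in the domain. On this region $f$ agrees with $T$ on one side of $\lambda'$, and differs from $T$ at every cell of the first line on the other side.

Fix $r\ge10L$. Call $x$ \emph{$z$-regular} if $f$ agrees on $B(x,r)$ with a $z$-periodic strip.

\begin{lem}\label{step}
Let $f$ be defined on $B(x,10r)$, and let $x$ be $z$-regular. Either all neighbors of $x$ are $z$-regular in the same direction, or some side of $B(x,r)$ is a fault. In the latter case $x$ and its neighbors are regular for the element of the fault.
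\end{lem}
\begin{proof}
Let $P$ be the strip, restricted to the lines meeting $B(x,r)$. Extend it by one line of $f$ on each side, using Lemma~\ref{spread}. Suppose the agreement polygon of $f$ and $P$ does not contain $B(x,r+1)$. Then one of its sides contains a side $\lambda$ of $B(x,r)$ transverse to the strip. The band on $\lambda$ branches, so $\lambda$ is a fault by Lemmas~\ref{branch} and~\ref{torus}. The last assertion follows from Lemma~\ref{fault}.
\end{proof}

\begin{lem}\label{exist}
The period $m$ can be chosen so that for each $r\geq 10L(m)$ there is $\rho$ with the following property: if a honeycomb is defined on $B(x,\rho)$, then $x$ is regular.
\end{lem}
\begin{proof}
Let $r_0=10L(m_0)$, let $N$ be the number of $G$-orbits of honeycombs on $B(0,4r_0)$, and let $m=m_0\,N!$. There are $g\in G$ and $0<n\le N$ such that $gf$ and $f(\cdot+ne_0)$ agree on a ball of radius $4r_0$ centered within $N$ of $x$. If their agreement polygon contains $B(x,2r)$, then $x$ is $g^{m/n}$-regular.

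Otherwise, slide the ball until it meets a side of the polygon. This gives a branching band of length $4r_0$ at bounded distance from $x$. Its midpoint is regular for the period $m_0$ and the radius $r_0$. Apply Lemma~\ref{step}, with these constants, throughout a ball containing this midpoint and $B(x,2r)$. Either $f$ is periodic on that ball, or it has a fault at bounded distance from $x$. In the second case, Lemma~\ref{fault} makes $f$ periodic on $B(x,2r)$ when $\rho$ is large. In both cases the period $m_0$ divides $m$.
\end{proof}

We fix this $m$ for the rest of the paper.

\begin{proof}[Proof of Theorem~\ref{thm:planes}]
If the plane has a fault, then the whole line through it is periodic, and so is the plane by Lemma~\ref{spread}. Otherwise all points are regular for one element and one direction, by Lemmas~\ref{exist} and~\ref{step}.
\end{proof}

\section{Coning off}\label{sec:cone}

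\begin{defn}[Axes and the graph $\hW$]
An \emph{axis} of $z$ is a bi-infinite $z$-periodic band. Let $\cZ$ be the set of elements that have an axis and whose centralizer is not virtually cyclic. Let
\[Q_K(z)=\{v\in W: d(v,zv)\le K\}.\]
The graph $\hW$ is obtained from $W$ by joining two vertices whenever they lie on a band contained in $Q_m(z)$ for some $z\in\cZ$. Its metric is $\hd$.
\end{defn}

Only boundedly many elements move a given vertex of $W$ by at most $K$. Hence the elements with an axis form finitely many conjugacy classes. For the same reason, for any finite set $A\subset G$, the centralizer $C(A)$ has finitely many orbits on $\bigcap_{z\in A}Q_K(z)$. Since strips embed, a sufficiently wide $z$-periodic strip forces $z\in\cZ$. We always take $r$ so large that a point can be $z$-regular only for $z\in\cZ$.

\begin{lem}\label{axes}
Let $z\in\cZ$.
\begin{enumerate}
\item A bi-infinite band at finite Hausdorff distance from an axis of $z$ is an axis of $z$.
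\item If $z'\in\cZ$ and $\langle z\rangle\cap\langle z'\rangle\ne1$, then $z'=z^{\pm1}$.
\item The $\hd$-diameter of $Q_K(z)$ is bounded in terms of $K$.
\end{enumerate}
\end{lem}
\begin{proof}
In (1), the distance from the axis is convex and bounded along the band, so it is constant. The two bands bound a strip by Lemma~\ref{trap}, and it is $z$-periodic by Lemma~\ref{spread}. In (2), it follows that $z$ and $z'$ have a common axis, so $z'$ and $z^{\pm1}$ agree on its slopes. For (3), any two axes of $z$ are joined by a band crossing such a strip, and this band lies in $Q_m(z)$. Finally, $Q_K(z)$ lies in a bounded neighborhood of the union of the axes.
\end{proof}

Let $z_1,\dots,z_n$ represent the conjugacy classes in $\cZ$. By Lemma~\ref{axes}(3) and cocompactness, $\hW$ is equivariantly quasi-isometric to the graph $\widehat G$ of the Main Theorem.

A subset of $W$ is \emph{$k$-covered} if it lies in a union of $k$ sets, each of which is a single vertex or is $Q_k(z)$ for some $z\in\cZ$. Taking bounded neighborhoods, or unions of boundedly many sets, changes $k$ by a bounded amount.

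\begin{lem}\label{triangle}
Flat triangles are $k$-covered for a bounded $k$. They therefore have bounded $\hd$-diameter.
\end{lem}
\begin{proof}
Take $\rho\ge100r$ as in Lemma~\ref{exist}. Call $x$ deep if $B(x,\rho)$ lies in the interior of the triangle. Unless the triangle has bounded size, the deep points form a smaller triangle at bounded distance from every point.

Consider two parallel faults that are sides of balls $B(x,r)$ with $x$ deep. The one farther from the opposite corner extends to within $20L$ of both other sides. Its periodicity then spreads over the second fault, so the two have the same element. Thus there are at most three elements of faults, up to inversion. By Lemma~\ref{step}, every deep point is regular for one of these or for the element at one fixed deep point. The diameter bound follows from Lemma~\ref{axes}(3), since the triangle is connected.
\end{proof}

\begin{thm}\label{hyp}
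The graph $\hW$ is hyperbolic, and $I(x,y)$ is at bounded Hausdorff $\hd$-distance from every $\hW$-geodesic joining $x$ and $y$.
\end{thm}
\begin{proof}
By Bowditch's criterion \cite[Prop.~3.1]{Bowditch}, applied to the connected sets $I(x,y)$, it suffices to check two conditions in $\hW$. First, $I(x,y)$ must have bounded diameter when $\hd(x,y)\le1$. This holds since bands are convex. Second, $I(x_1,x_2)$ must lie in a bounded neighborhood of $I(x_1,x_3)\cup I(x_3,x_2)$.

Two points of $I(x_1,x_2)$ equidistant from $x_1$ lie in a flat rhombus by Lemma~\ref{para}, so they are at bounded $\hd$-distance. It is thus enough to treat one geodesic, and we take one through $x_1'$ and $x_2'$ as in (W3). Its outer parts lie in the other two intervals. Its middle part is the base of a flat triangle, by Lemma~\ref{trap} with $Y=\{x_3'\}$.
\end{proof}

To prove acylindricity we need to control entire intervals. We begin by showing that a fault can cross a long band in $Q_K(z)$ only if its element is $z$.

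\begin{lem}\label{cross}
For each $K$ there is $M$ with the following property. Let $f$ be a honeycomb with a side that maps to a band, and let $\beta\subseteq Q_K(z)$, with $z\in\cZ$, be the subband of radius $M$ about a point $o$ of this side. Suppose the domain contains half of $B(o,M)$. Let $\lambda$ be a fault whose $M$-neighborhood lies in the domain and whose line meets the side transversely at $o$. Then the element $y$ of $\lambda$ is $z^{\pm1}$.
\end{lem}
\begin{proof}
Let $h=100L+10m(10K+m)$, and take $M$ much larger than $h$ and $\kappa K$. Let $B$ be the ball of radius $h$ about the point of the line of $\lambda$ at distance $10h$ from $o$. By Lemma~\ref{fault}, $f$ agrees with a torus plane $T$ on half of $B$, and differs from $T$ on the next line. Consequently:
\begin{equation}\tag{$\dagger$}
\parbox{0.85\textwidth}{If $gf(u)=f(u+v)$ for all $u\in B$, where $g\in G$ and $0<|v|\le10K+m$, then $v$ is parallel to $\lambda$.}
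\end{equation}
Indeed, $g^m$ agrees on a unit triangle with the element translating $T$ by $mv$, so it is that element. If $v$ were not parallel to $\lambda$, this would give $f=T$ somewhere on the next line.

By Lemma~\ref{band}, the distance to $z\beta$ is a constant $w\le K$ along $\beta$, except within $K$ of its ends. Let $Z$ be the trapezoid from $\beta$ to $z\beta$ given by Lemma~\ref{trap}, and let $A$ consist of the first $20h$ lines of $f$ along $\beta$. Add the lines of $Z$, $zZ$ and $zA$ to $A$ one at a time, deleting end cells as needed. Each new line is adjacent to a line already placed. It cannot differ from a line already placed along the same slope. For otherwise we have branching, and Lemmas~\ref{branch} and~\ref{spread} make $f$ periodic on $B$ in the direction of $\beta$, contrary to $(\dagger)$.

So these lines form a single honeycomb. On $A\cup Z$, the element $z$ acts as a lattice isometry that preserves the direction of $\beta$ and moves $o$ by at most $K$. If this is a reflection or a glide reflection, then $z^2$ translates $\beta$ along itself by at most $2K$, and nontrivially since $z$ has infinite order. Lemma~\ref{spread} again contradicts $(\dagger)$. Hence $z$ acts as a translation, which is parallel to $\lambda$ by $(\dagger)$. Thus $z^m$ is a power of $y$, and Lemma~\ref{axes}(2) applies.
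\end{proof}

\begin{lem}\label{concat}
For each $k$ there is $k'$ such that if $v\in I(x,y)$ and both $I(x,v)$ and $I(v,y)$ are $k$-covered, then $I(x,y)$ is $k'$-covered.
\end{lem}
\begin{proof}
Any other $p\in I(x,y)$ is opposite $v$ in a flat parallelogram, whose sides at $v$ lie in $I(x,v)$ and $I(v,y)$. We may ignore those $p$ for which one of these sides has length at most 10. The interior of the parallelogram is a honeycomb. Its two sides nearest to $v$ will be called its legs. They start at a neighbor of $v$ and run toward $x$ and $y$, and they determine the honeycomb by Lemma~\ref{unique}(2).

Shorten both legs by three cells. By Lemma~\ref{fewbands}, the resulting honeycombs fall into boundedly many families, each consisting of restrictions of a single map $f$. In coordinates along the legs, the domain $D$ of $f$ is a union of parallelograms $[0,s]\times[0,t]$. It suffices to cover $f(D)$.

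The two legs of $D$ are $(k+2)$-covered. If the ends of a band $\beta$ lie in $Q_j(z)$, then $\beta\subseteq N_j(z\beta)$ by convexity, and so $\beta\subseteq Q_{3j}(z)$. Put $K=3(k+2)$. We can thus mark boundedly many points on the legs, including their ends, so that each band between consecutive marks is a single edge or lies in some $Q_K(z)$. Choose such a $z\in\cZ$ for each of the latter bands.

Take $M$ from Lemma~\ref{cross}, and take $\rho\ge100(M+r)$ as in Lemma~\ref{exist}. Call $(s,t)$ deep if $s,t\ge\rho$ and $(s+\rho,t+\rho)\in D$. The set of deep points is connected, and it contains $(\rho,\rho)$ if it is nonempty. Every point of $D$ is at bounded distance from a deep point or from a leg.

Consider a fault that is a side of $B(u,r)$ with $u$ deep. Follow its line in the direction of decreasing coordinates until it meets a leg. By Lemma~\ref{fault}, the fault continues to within bounded distance of the meeting point. If this point is within $M$ of a mark, then the element of the fault moves that mark a bounded distance. Otherwise it is a chosen element or its inverse, by Lemma~\ref{cross}. So only boundedly many elements of faults occur. By Lemma~\ref{step}, every deep point is regular for one of them or for the element at $(\rho,\rho)$.
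\end{proof}

\begin{thm}\label{cover}
For each $D$ there is $k$ such that $I(x,y)$ is $k$-covered whenever $\hd(x,y)\le D$.
\end{thm}
\begin{proof}
For $D=1$ the interval is an edge or a band in some $Q_m(z)$. For $D>1$, choose $u$ with $\hd(x,u),\hd(u,y)<D$, and let $x',u',y'$ be a quasi-median of $x,u,y$. By induction, $I(x,x')\subseteq I(x,u)$ and $I(y',y)\subseteq I(u,y)$ are covered. The vertices $x',y'$ are corners of a flat triangle. Unless $d(x',y')\le2$, they lie within distance 2 of a band $\sigma$ in its interior. Then $I(x',y')\subseteq N_2(\sigma)$, which is covered by Lemma~\ref{triangle}. Now apply Lemma~\ref{concat} twice.
\end{proof}

\section{Acylindricity}\label{sec:acyl}

Fix an integer $\delta\ge L$ such that geodesic triangles in $\hW$ are $\delta$-slim, and such that $\delta$ bounds the diameter in Lemma~\ref{triangle} and the Hausdorff distance in Theorem~\ref{hyp}. Along a geodesic of $W$, the $\hd$-distance from the initial vertex is then nondecreasing up to an error $\delta$.

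\begin{lem}\label{orbit}
For each integer $\epsilon\ge0$ there is $k$ with the following property. Put $\eta=\epsilon+\delta$. Let $\gamma$ be a $\hW$-geodesic of length $10^4\eta$, and let $E\subseteq G$ consist of elements moving every point of $\gamma$ by at most $\epsilon$. Then there is a vertex $v$ within $3\eta$ of $\gamma$ such that $Ev$ is finite and $k$-covered.
\end{lem}
\begin{proof}
Case 1: Some band $\sigma=(a_0,\dots,a_n)$ within $3\eta$ of $\gamma$ has $\hd(a_0,a_n)\ge1000\eta$. Shorten it so that equality holds. Let $v$ be its first cell at $\hd$-distance $500\eta$ from $a_0$. Let $\sigma_0$ be the subband between the first cells at $\hd$-distances $100\eta$ and $900\eta$. Each $g\in E$ moves the cells of $\sigma$ by at most $7\eta$ in $\hW$.

Suppose $d(\cdot,g\sigma)$ strictly decreases from $a_0$ to $a_j$. Then $a_j\in I(a_0,c)$ for a point $c$ of $g\sigma$ nearest to $a_0$. As $g\sigma$ is convex, $c$ is itself a vertex of any quasi-median of $a_0,c,ga_0$. So $c$ is within $\delta$ of $I(a_0,ga_0)$ in $\hW$, and hence $\hd(a_0,a_j)\le10\eta$. The same holds at the other end. By Lemma~\ref{band}, $d(\cdot,g\sigma)$ therefore has a constant value $w_g$ on $\sigma_0$.

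By Lemma~\ref{trap}, each subband of $\sigma_0$ of length at most $w_g$ is the base of a flat triangle, so it has $\hd$-diameter at most $\delta$. In particular $w=\max_g w_g$ is less than the length of $\sigma_0$. Let $Z_g$ be the trapezoid from $\sigma_0$ to $g\sigma$. Its slanted segments have $\hd$-diameter at most $\delta$. Comparing $\hd$-distances from $ga_0$ shows that $gv$ lies on the top of $Z_g$. A slanted segment joins $gv$ to a cell of $\sigma_0$ at $\hd$-distance at least $300\eta$ from both ends, and thus at $d$-distance at least $100(w+L)$ from both ends. Since $Ev\subseteq N_w(\sigma_0)$, the set $Ev$ is finite.

Suppose two of the trapezoids, without their slanted sides, leave $\sigma_0$ along the same slope and are not nested. Then some line branches. By Lemmas~\ref{branch} and~\ref{spread} there is a single $z$ such that all lines of all $Z_g$ are $z$-periodic, except within $10(w+L)$ of their ends. Thus $Ev\subseteq Q_m(z)$. If $z\in\cZ$ we are done. Otherwise $w$ is bounded, and we apply Theorem~\ref{cover} to $\sigma_0$.

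If there is no such pair, then $Ev$ lies in two trapezoids. Each is the union of a triangle and a parallelogram, and the parallelogram lies in the interval between its acute corners. These are covered by Lemma~\ref{triangle} and Theorem~\ref{cover}.

Case 2: There is no such band. Let $x,y$ be the ends of $\gamma$, and let $v\in I(x,y)$ be within $\delta$ of its midpoint. Let $g\in E$ and $p=gv\in I(gx,gy)$. A quasi-median of $gx,x,gy$ provides $c\in I(gx,gy)\cap I(x,gy)$ with $\hd(gx,c)\le2\eta$. Since $p$ is far from $gx$, we have $p\notin I(gx,c)$.

If $p\notin I(c,gy)$, then Lemma~\ref{para} gives a parallelogram with obtuse corners $c,p$ and acute corners $s\in I(gx,c)$ and $t\in I(c,gy)$. If $d(s,c)\ge2$, its interior line next to the side from $s$ to $p$ is a band as in Case~1. Hence $d(p,t)=d(s,c)=1$.

In either event $p\in N_1(I(x,gy))$. Repeating the argument at the other end gives $Ev\subseteq N_2(I(x,y))$. This set is finite, and it is covered by Theorem~\ref{cover}.
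\end{proof}

\begin{thm}\label{acyl}
The action of $G$ on $\hW$ is acylindrical.
\end{thm}
\begin{proof}
Let $E$ be the set of elements moving both $x$ and $y$ by at most $\epsilon$. They move every point of a geodesic $[x,y]$ by an amount bounded in terms of $\epsilon$. Apply Lemma~\ref{orbit} near each end of this geodesic. We obtain $k$, depending only on $\epsilon$, and vertices $v,v'$ such that $Ev$ and $Ev'$ are $k$-covered. Moreover $\hd(v,v')$ is as large as we wish once $\hd(x,y)$ is large.

Only boundedly many $g\in E$ send $v$ or $v'$ to one of the single vertices in these covers. If $gv$ lies in a member $Q_k(\zeta)$ of the cover, then $g^{-1}\zeta g$ is one of the boundedly many elements moving $v$ by at most $k$. The same applies at $v'$. Hence the rest of $E$ lies in boundedly many cosets of subgroups $C(z)\cap C(z')$, where $z,z'\in\cZ$, $v\in Q_k(z)$ and $v'\in Q_k(z')$.

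By Lemma~\ref{axes}(3), such a subgroup moves $v$ and $v'$ by $\hd$-distances bounded in terms of $k$. If $\hd(v,v')$ is large enough, Lemma~\ref{orbit} therefore applies to the whole subgroup, with a larger $\epsilon$. So the subgroup has a finite orbit in $W$, and it is finite. Its order is bounded by (G2).
\end{proof}

\section{Main Result}\label{sec:main}

It remains to find the subgroups with bounded orbits. Call an infinite order element \emph{axial} if it has a nontrivial power in common with an element of $\cZ$.

We use the following observation. If $c$ acts as a nontrivial translation on a plane and also preserves a bi-infinite band, then it translates the plane parallel to some $e_j$. Otherwise the intervals $I(u,c^iu)$, for $u$ in the plane, contain arbitrarily wide parallelograms. But by convexity they lie in a fixed neighborhood of the band.

\begin{lem}\label{six}
An infinite order element $c$ that is not axial commutes with at most six elements of $\cZ$.
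\end{lem}
\begin{proof}
If $z\in\cZ$ commutes with $c$, then $\langle c,z\rangle\cong\Z^2$ preserves a plane $P_z$ by (G3). After replacing $c$ by $c^6$, it acts on each $P_z$ as a translation. We claim that any two of these planes $P_z,P_{z'}$ are at finite Hausdorff distance.

Suppose $c$ translates $P_z$ along its bands. By the observation it does the same to $P_{z'}$. Join invariant bands of the two planes by a strip, using Lemma~\ref{trap}. None of the lines of this strip, and none of the parallel lines of the two planes, can branch. For otherwise $P_z$ would be periodic in the direction of $c$, and $c$ would be axial. Hence $P_z=P_{z'}$.

Otherwise, choose $u\in P_z$ and $u'\in P_{z'}$. Then $P_z$ lies in the union of the intervals $I(c^{-i}u,c^iu)$. By Corollary~\ref{isom} these lie within $2d(u,u')+1$ of $P_{z'}$. The claim follows by symmetry.

Fix $z$. Each $z'$ has an orbit in a neighborhood of $P_z$, so it has a nontrivial power in $\langle c,z\rangle$. By the observation, some power of $z'$ translates $P_z$ along one of its three families of bands. Lemma~\ref{axes}(2) leaves two choices of $z'$ for each family.
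\end{proof}

\begin{lem}\label{seven}
If $A\subseteq\cZ$ has seven elements, then $C(A)$ is finite or is commensurable with $\langle y\rangle$ for some $y\in\cZ$.
\end{lem}
\begin{proof}
Fix $z\in A$. By Lemma~\ref{six}, each infinite order element of $C(A)$ has a nontrivial power in common with some $y\in\cZ$. This $y$ commutes with $z$, by Lemma~\ref{axes}(2) applied to $y$ and $zyz^{-1}$.

If $y\in\cZ\cap C(z)$ and $y\ne z^{\pm1}$, then $\langle y,z\rangle$ preserves a plane. By the observation and Lemma~\ref{axes}(1), this plane lies in $Q_m(y)\cap Q_m(z)$. Since $C(z)$ has finitely many orbits on $Q_m(z)$, the set $\cZ\cap C(z)$ consists of finitely many $C(z)$-conjugacy classes.

By (G1), $C(z)$ is virtually $F_k\times\Z$. In such a group, a subgroup that is not virtually cyclic contains $F_2$ or $\Z^2$. It therefore contains infinitely many infinite order elements, no two of which have conjugate nontrivial powers. So $C(A)$ is virtually cyclic, and the lemma follows.
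\end{proof}

\begin{thm}\label{elliptic}
An infinite subgroup $H$ with bounded orbits in $\hW$ has a finite index subgroup that centralizes some $z\in\cZ$.
\end{thm}
\begin{proof}
Fix a vertex $x$, and let $\Omega\subseteq\partial W$ be the set of accumulation points of $Hx$. It is nonempty, compact and $H$-invariant. For $\xi\in\Omega$ let $\cZ(\xi)=\{z\in\cZ:z\xi=\xi\}$.

By (G4), $\xi$ is represented by a ray $\alpha$ that is a limit of geodesics from $x$ to points of $Hx$. By Theorem~\ref{cover} these geodesics are $k$-covered for a fixed $k$. Each vertex lies in only finitely many sets $Q_k(z)$, so passing to a subsequence shows that $\alpha$ is $k$-covered. Thus $\alpha$ meets some $Q_k(z)$ infinitely often, and $\cZ(\xi)\ne\varnothing$.

If $\cZ(\xi)$ has at most six elements, put $\Phi(\xi)=\cZ(\xi)$. Otherwise let $A$ consist of seven of them. Then $\alpha\subseteq\bigcap_{z\in A}Q_K(z)$ for some $K$, so $\alpha$ lies in finitely many $C(A)$-orbits. By Lemma~\ref{seven}, $\alpha$ stays at finite distance from an axis of some $y\in\cZ$. Two elements with this property have a nontrivial power in common. So $\Phi(\xi)=\{y,y^{-1}\}$ does not depend on $A$, by Lemma~\ref{axes}(2).

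We have defined an equivariant map $\Phi$ from $\Omega$ to the countable set of nonempty finite subsets of $\cZ$. It is Borel, because fixed sets in $\partial W$ are closed. We finish with the usual maximum principle for stationary measures. Let $\mu$ be a probability measure on $H$ with full support. By compactness there is a probability measure $\nu$ on $\Omega$ with $\nu=\sum_h\mu(h)\,h_*\nu$. The measure $\Phi_*\nu$ satisfies the same equation, so its atoms of maximal mass form a finite $H$-invariant set. Hence $H$ has a finite orbit in its conjugation action on $\cZ$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $z_1,\dots,z_n$ represent the conjugacy classes in $\cZ$. Their centralizers have the stated form by (G1), and $\widehat G$ is equivariantly quasi-isometric to $\hW$. Part (1) follows from Theorems~\ref{hyp} and~\ref{acyl}. One direction of (2) is Theorem~\ref{elliptic}, and the other is clear.

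For (3), an acylindrically hyperbolic group has finite center \cite{Osin}. Each $C(z_i)$ has infinite center and is not virtually cyclic, so it has bounded orbits in $Y$. The generating set of $\widehat G$ therefore moves a basepoint of $Y$ a bounded distance.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sub}]
A subgroup with unbounded orbits in $\widehat G$ is virtually cyclic or acylindrically hyperbolic. An infinite subgroup with bounded orbits is virtually a subgroup of $F_k\times\Z$, and so it is virtually $F\times\Z$ or virtually free. An infinite virtually free group acts on a tree with finite stabilizers of bounded order, so it too is virtually cyclic or acylindrically hyperbolic.

In an acylindrical action every element is loxodromic or has bounded orbits, and loxodromic elements have virtually cyclic centralizers \cite{Osin,DGO}. An infinite order element with bounded orbits has a nontrivial power in a subgroup $F_k\times\Z$ with $k\ge1$, and hence in a subgroup $\Z^2$.
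\end{proof}

\end{document}
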